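# Inverse spectral theory for ergodic potentials. The density of states and the Lyapunov exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

We solve the inverse problem for the density of states of ergodic Schrödinger operators $-\frac{d^2}{dx^2}+q$ in $L^2(\mathbb R)$ with $\mathbb E(q^2)<\infty$. There are three results. First, we characterize the Lyapunov exponents $\gamma$ of these operators, and hence their densities of states $\Delta\gamma/2\pi$, by positivity, subharmonicity, free asymptotics, and the finiteness of one sum rule. Earlier work of Kotani produced stationary potentials which need not be ergodic. Second, every admissible $\gamma$ is realized by an operator with Anderson localization on all of $\{\gamma>0\}$. Third, on a bounded interval the density of states can be any measure with bounded logarithmic potential, the Lyapunov exponent can be any smooth nonnegative function, and mobility edges can be placed at will.

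## 1. Introduction

Our subject is the operator

$$(1.1)\qquad H=-\frac{d^2}{dx^2}+q$$

in $L^2(\mathbb R)$, where $q$ is drawn from a probability measure $P$ on the real functions in $L^2_{\rm loc}(\mathbb R)$. We will call $P$ *stationary* if it is translation invariant and

$$(1.2)\qquad \mathbb E(q^2):=\mathbb E\int_0^1q(x)^2\,dx<\infty,$$

and *ergodic* if, in addition, invariant events have probability $0$ or $1$.

Let $\chi_\ell$ be the characteristic function of $[0,\ell]$. Let $T(x,y;z)$ be the matrix taking $(\psi(y),\psi'(y))$ to $(\psi(x),\psi'(x))$ for solutions of $-\psi''+q\psi=z\psi$. Writing $\mu(f)=\int f\,d\mu$, the density of states and the Lyapunov exponent of a stationary $P$ are

$$(1.3)\qquad N_P(f)=\mathbb E\operatorname{Tr}(\chi_1f(H)\chi_1),\qquad \gamma_P(z)=\lim_{L\to\infty}L^{-1}\,\mathbb E\log\|T(L,0;z)\|.$$

For a single half-line operator, one knows exactly which spectral data occur. The $m$-function, the spectral measure $\rho$, and Simon's $A$-amplitude [24] are equivalent data; the passage from $\rho$ to $A$ is the formula of Gesztesy and Simon [11, (1.21)]. Remling [23] characterized the $A$'s that come from potentials.

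When $q$ is random, the deterministic data are the means of $m$, $\rho$, and $A$. For bounded ergodic $q$, the identities of Johnson and Moser [13] give $\operatorname{Re}\mathbb Em=-\gamma_P$ and $\mathbb E\,d\rho(\lambda)=N_P((-\infty,\lambda])\,d\lambda$. Thus, $N_P$ carries the same information as the mean $A$-amplitude. We will determine which $N_P$ occur.

Let $\mathcal G$ be the set of functions $\gamma:\mathbb C\to[0,\infty)$ with the following properties.

(i) $\gamma$ is subharmonic on $\mathbb C$, harmonic on $\mathbb C\setminus\mathbb R$, and $\gamma(\bar z)=\gamma(z)$.

(ii) $\gamma(iy)/\sqrt{y/2}\to1$ as $y\to+\infty$.

(iii) With $N=\Delta\gamma/2\pi$, a positive measure on $\mathbb R$,

$$(1.4)\qquad S(\gamma):=\frac{16}{3}\int_{-\infty}^0|\lambda|^{3/2}\,dN(\lambda)+\frac8\pi\int_0^\infty\gamma(\lambda)\sqrt\lambda\,d\lambda<\infty .$$

THEOREM 1.1. *A measure $N$ is the density of states of an ergodic $P$ if and only if $N=\Delta\gamma/2\pi$ for some $\gamma\in\mathcal G$. In that case $\gamma_P=\gamma$, and one can choose $P$ with $\mathbb E(q^2)=S(\gamma)$, the least possible value. If $\operatorname{supp}N\subset[-R,\infty)$ and $\gamma=0$ on $[\Lambda,\infty)$, one can also arrange that $q$ is real analytic and $|q-\Lambda|\le2(\Lambda+R)$.*

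*Remarks.* 1. The necessity is essentially known [4], [13], [16], [21]. The periodic inverse problem was solved by Marchenko and Ostrovskii [20]. Kotani [16], and for Jacobi matrices Carmona and Kotani [2], showed that conditions of this kind, phrased in terms of Herglotz functions, suffice for the existence of a *stationary* $P$. This does not give an ergodic $P$: the density of states of a stationary $P$ is the average over its ergodic components, and no component need have the average value.

2. Ergodic solutions are known for special data, notably when $\gamma$ vanishes on the spectrum (see, e.g., [26]). For lattice operators there are the perturbative constructions of Craig [3] and Pöschel [22]. We know of no earlier solution for general data.

3. $\mathcal G$ is convex. So the average of the densities of states of two ergodic operators is again that of an ergodic operator. This is the counterpart of the convexity of the set of half-line spectral measures, exploited in [12].

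4. We do not claim that $P$ is unique, and we do not characterize the subclass that comes from bounded potentials.

One can prescribe localization at the same time.

THEOREM 1.2. *The measure $P$ in Theorem 1.1 can be chosen so that, almost surely, $H$ has only point spectrum in $\{\lambda\mid\gamma(\lambda)>0\}$, and every eigenfunction $e$ with eigenvalue $\lambda$ in this set satisfies*

$$(1.5)\qquad \limsup_{r\to\infty}\frac1{2r}\log\int_{|x|>r}|e(x)|^2\,dx\le-\gamma(\lambda).$$

No regularity of $N$ is assumed; it may be purely singular. Here are two consequences.

THEOREM 1.3. *Let $\mu$ be a finite measure with compact support in $(-\infty,b)$. There is an ergodic $P$ with $N_P=\mu$ on $(-\infty,b)$ if and only if*

$$(1.6)\qquad \sup_{\lambda\in\mathbb R}\int\log\frac1{|\lambda-\lambda'|}\,d\mu(\lambda')<\infty .$$

*One can then take $q$ bounded and real analytic, with pure point spectrum and exponentially decaying eigenfunctions below $b$.*

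THEOREM 1.4. *Let $F\in C^\infty(\mathbb R)$, $F\ge0$, and let $I$ be a compact interval. There is an ergodic $P$, with $q$ bounded and real analytic, such that $I$ lies in the spectrum, $\gamma_P=F$ on $I$, and the conclusion of Theorem 1.2 holds.*

*Remark.* Theorem 1.3 is a converse to the positivity argument behind the log-Hölder continuity theorem of Craig and Simon [4]. In Theorem 1.4, the spectrum is purely absolutely continuous in the interior of $I\cap\{F=0\}$ by Kotani's theorem [15]. Every closed set is the zero set of some $F$, so every pattern of mobility edges occurs. For earlier examples with coexisting spectral types, see [8].

The proof places the randomness in the spectral data. We take a reflectionless potential whose eigenvalues and norming constants $(\lambda,c)$ form a Poisson process of intensity $d\nu(\lambda)\,dc/c$, where

$$(1.17^{*})\qquad dN=2\gamma\,d\nu .$$

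This relation is borrowed from soliton gas theory, where it is called the nonlinear dispersion relation [7], [17]. It also appears in the thermodynamics of the Toda and KdV equations [27], [1]. The integration over $c$ is a form of spectral averaging, as in [25].

General $\gamma$ are reached only as limits of such gases, and limits destroy ergodicity. The main point is that inserting one soliton changes the density of states in a window of length $\ell$ by $O(1/\ell)$, *with a constant independent of the gas*. This lets us show that the relation $dN=2\gamma\,d\nu$, in a form that survives the limit, is inherited by the ergodic components. A Liouville theorem then forces them all to have the same density of states.

Section 2 contains the potential theory, and Section 3 the direct problem. In Sections 4 and 5, we construct the gas. Theorem 1.1 is proven in Section 6, Theorem 1.2 in Section 7, and Theorems 1.3 and 1.4 in Section 8.

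## 2. The class $\mathcal G$

Given $\Lambda\in\mathbb R$, put $\kappa=\sqrt{\Lambda-z}$ with $\operatorname{Re}\kappa>0$, and $p=\sqrt{\Lambda-\lambda}$ for $\lambda<\Lambda$. The Green's function and harmonic measure of $\mathbb C\setminus[\Lambda,\infty)$ are

$$(2.1)\qquad G_\Lambda(z,\lambda)=\log\left|\frac{\kappa+p}{\kappa-p}\right|,\qquad \omega_\Lambda(z,d\lambda)=\frac1\pi\operatorname{Re}\Big(\frac{\kappa}{\lambda-z}\Big)\frac{d\lambda}{\sqrt{\lambda-\Lambda}} .$$

Each $\gamma\in\mathcal G$ is locally bounded, so $N=\Delta\gamma/2\pi$ has no atoms. By (1.4), $N((-\infty,\Lambda))<\infty$.

LEMMA 2.1. *Let $\gamma\in\mathcal G$.*

(a) *For every $\Lambda$ and every $z\notin[\Lambda,\infty)$,*

$$(2.2)\qquad \gamma(z)=\operatorname{Re}\kappa+\int_\Lambda^\infty\gamma(\lambda)\,\omega_\Lambda(z,d\lambda)-\int_{-\infty}^\Lambda G_\Lambda(z,\lambda)\,dN(\lambda).$$

(b) $\gamma(\lambda)\to0$ *as* $\lambda\to+\infty$.

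(c) *The mean of $|\gamma(z)-\operatorname{Re}\sqrt{-z}|^2$ over the disk $|z|<r$ tends to $0$ as $r\to\infty$. In particular, $N$ determines $\gamma$.*

*Proof.* (a) The function $\gamma+\int G_\Lambda\,dN$ is nonnegative and harmonic in $\operatorname{Re}\kappa>0$. It is therefore $c\operatorname{Re}\kappa$ plus the Poisson integral of its boundary measure. The Green potential contributes nothing to that measure. The locally bounded function $\gamma$ contributes its boundary values, and $\gamma(\lambda+i0)=\gamma(\lambda)$ because $N$ lives on $\mathbb R$. Property (ii) gives $c=1$.

(b) Take $\Lambda=0$, drop the last term in (2.2), and average over the unit disk about a large $\lambda$. By subharmonicity,
$$\gamma(\lambda)\le C\lambda^{-1/2}+C\int_{\lambda/2}^\infty\gamma(t)\,dt\to0.$$

(c) Take $\Lambda=0$. By (b), the Poisson integral is bounded and tends to $0$ as $|z|\to\infty$. By scaling, the root mean square of $G_0(\cdot,\lambda)$ over $|z|<r$ is at most $C\min(1,\sqrt{|\lambda|/r})$. Now use Minkowski's inequality and dominated convergence. Two elements of $\mathcal G$ with the same $N$ differ by an entire harmonic function, which therefore vanishes. □

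Let $\mathcal G_0$ be the set of $\gamma\in\mathcal G$ for which there are $R,\Lambda$ and $\delta>0$ with

$$(2.3)\qquad \operatorname{supp}N\subset[-R,\infty),\qquad \gamma=0\text{ on }[\Lambda,\infty),\qquad \gamma(\lambda)\ge\delta\sqrt{\Lambda-\lambda}\ \text{ for }\lambda<\Lambda .$$

LEMMA 2.2. *Every $\gamma\in\mathcal G$ is a locally uniform limit of $\gamma_n\in\mathcal G_0$ with $\limsup S(\gamma_n)\le S(\gamma)$ and $\Lambda_n\to\infty$. If $\gamma$ satisfies the first two conditions in (2.3), one can instead take $R_n=R$ and $\Lambda_n=\Lambda$.*

*Proof.* We make three successive approximations.

First, add $\int_{-\infty}^{-R}G_0(z,\lambda)\,dN(\lambda)$ to $\gamma$, with $R>0$. This removes the part of $N$ below $-R$. The added term is nonnegative and vanishes on $[0,\infty)$, so it is subharmonic near that half-line. The sum is in $\mathcal G$, has no larger $S$, and tends to $\gamma$ locally uniformly as $R\to\infty$.

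Second, suppose $\operatorname{supp}N\subset[-R,\infty)$. Define $\gamma^\varepsilon=(\gamma-\varepsilon)_+$ on $[-R,\infty)$, and elsewhere
$$\gamma^\varepsilon(z)=\operatorname{Re}\sqrt{-R-z}+\int_{-R}^\infty(\gamma(\lambda)-\varepsilon)_+\,\omega_{-R}(z,d\lambda).$$
By (2.2), $(\gamma-\varepsilon)_+\le\gamma^\varepsilon\le\gamma$ everywhere. The function $\gamma^\varepsilon$ is upper semicontinuous. It inherits the submean inequality on $[-R,\infty)$ from $(\gamma-\varepsilon)_+$, so $\gamma^\varepsilon\in\mathcal G$. By Lemma 2.1(b), it vanishes on $[\Lambda,\infty)$ for all large $\Lambda$. As $\varepsilon\downarrow0$, the measures $\Delta\gamma^\varepsilon$ converge vaguely and stay supported in $[-R,\infty)$. Hence $\limsup S(\gamma^\varepsilon)\le S(\gamma)$.

Third, if $\gamma$ satisfies the first two conditions in (2.3), then $(1-\delta)\gamma+\delta\operatorname{Re}\sqrt{\Lambda-z}$ is in $\mathcal G_0$. Let $\delta\downarrow0$ and use that $S$ is affine. □

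Since $\gamma$ can be discontinuous, we need the following to pass to limits.

LEMMA 2.3. *Let $\gamma_n\to\gamma$ locally uniformly, all in $\mathcal G$. Let $0\le M_n\le N_n$, with $M_n\to M$ vaguely on an open set $J\subset\mathbb R$. Let $F_n(\lambda,s)$ be continuous, locally Lipschitz in $s$ uniformly in $n$, and locally uniformly convergent to $F$. Then $F_n(\lambda,\gamma_n(\lambda))M_n\to F(\lambda,\gamma(\lambda))M$ vaguely on $J$.*

*Proof.* Let $0\le\zeta\in C_0^\infty(\mathbb C)$. The distribution $\Delta(\zeta\gamma)$ is a finite signed measure. Radial mollifications of $\zeta\gamma$ converge to it boundedly at every point. Mollifying and integrating by parts, we get
$$\Big|\int\zeta\gamma\,d(N_n-N)\Big|\le C\sup|\gamma_n-\gamma|,$$
the supremum being over a neighborhood of $\operatorname{supp}\zeta$. Thus, $\int\zeta\gamma_n\,dN_n\to\int\zeta\gamma\,dN$. If $b\ge\gamma$ is continuous, then $b\ge\gamma_n-o(1)$ on $\operatorname{supp}\zeta$, so
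$$\limsup_n\int\zeta|b-\gamma_n|\,dN_n\le\int\zeta(b-\gamma)\,dN .$$
By upper semicontinuity, we can make the right side as small as we wish. So we may replace $\gamma_n$ and $\gamma$ by $b$, and then the assertion is clear. □

## 3. The direct problem

Let $D_\ell$ be the counting measure of the Dirichlet eigenvalues on $[0,\ell]$. Gronwall's inequality and the Prüfer equation give

$$(3.1)\qquad \log\|T(x,y;z)\|\le\Big|\int_y^x(1+|z|+|q|)\Big|,\qquad D_\ell((-\infty,\lambda])\le\int_0^\ell(1+|\lambda|+|q|).$$

Put $d^{-1}=1+|\lambda|+\int_x^{x+1}|q|$. Comparing a real solution with its tangent line on an interval of length $cd$, one finds

$$(3.2)\qquad \int_x^{x+1}\psi^2\ge c'd^3\,(\psi(x)^2+\psi'(x)^2).$$

For stationary $P$, there are almost surely infinitely many unit intervals on each half-line on which $\int|q|$ stays bounded. By (3.2), two solutions with Wronskian $1$ cannot both be $L^2$ there. So $H$ is limit point at both ends.

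Imposing Dirichlet conditions at $0$ and $\ell$ changes the resolvent by an operator of rank at most two, whose trace norm is at most $4/|\operatorname{Im}z|$. By the Helffer–Sjöstrand formula, for $f\in C_0^\infty(\mathbb R)$,

$$(3.3)\qquad |\operatorname{Tr}(\chi_\ell f(H)\chi_\ell)-D_\ell(f)|\le C_f ,$$

where $C_f$ *depends only on $f$*. Hence, for stationary $P$,

$$(3.4)\qquad |N_P(f)-\ell^{-1}\mathbb ED_\ell(f)|\le C_f/\ell .$$

Write $N_q,\gamma_q$ for the density of states and Lyapunov exponent of the ergodic component containing $q$. By the theorems of Birkhoff and Kingman, $\ell^{-1}D_\ell(f)\to N_q(f)$ and $\ell^{-1}\log\|T(\pm\ell,0;z)\|\to\gamma_q(z)$, almost surely and in $L^1$, for each $f$ and $z$.

For real $\lambda$ and $\ell\ge1$, define

$$(3.5)\qquad r_\ell(\lambda)=\frac1{2\ell}\log\max_\psi\frac{\int_0^{\ell+1}\psi^2}{\int_\ell^{\ell+1}\psi^2},$$

the maximum being over nonzero real solutions at energy $\lambda$. By (3.2),
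$$0\le\ell\, r_\ell(\lambda)\le\max_{0\le x\le\ell}\log\|T(x,\ell;\lambda)\|+C\log\Big(2+\ell+|\lambda|+\int_\ell^{\ell+1}|q|\Big).$$
Translate by $\ell$ and apply Kingman's theorem. We see that $\mathbb Er_\ell$ is locally bounded in $\lambda$, uniformly in $\ell$, and that

$$(3.6)\qquad \lim_{\ell\to\infty}\mathbb E\,(r_\ell(\lambda)-\gamma_q(\lambda))_+=0\qquad\text{for each }\lambda\in\mathbb R .$$

We topologize potentials by locally uniform convergence of $Q(x)=\int_0^xq$. The vector $(\psi,\psi'-Q\psi)$ solves a linear system whose coefficients are polynomials in $Q$ and $z$. So $T$, $D_\ell(f)$, and $r_\ell(\lambda)$ are continuous in the potential and the energy.

A sequence of laws $P_n$ with $\sup_{n,x}\mathbb E_n\int_x^{x+1}q^2<\infty$ is tight, and $\mathbb E\int_0^1q^2$ is lower semicontinuous under weak convergence. By (3.1) and (3.2), $D_\ell(f)$ and $r_\ell(\lambda)$ are bounded in $L^2(P_n)$. So if $P_n\to P$, then expectations of continuous functions of these quantities, of at most linear growth, converge locally uniformly in $\lambda$. We use this without further comment.

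THEOREM 3.1. *If $P$ is stationary, then $\gamma_P\in\mathcal G$, $\Delta\gamma_P=2\pi N_P$, and $S(\gamma_P)\le\mathbb E(q^2)$. If $q$ is bounded, then $S(\gamma_P)=\mathbb E(q^2)$.*

*Proof.* Along $L=2^n$, the limit in (1.3) is a decreasing limit of nonnegative symmetric subharmonic functions. So $\gamma_P$ has these properties too.

Let $\operatorname{Im}z\ge0$ and $\operatorname{Re}k>0$. Let $\psi,\varphi$ be the solutions with initial data $(1,-ik)$ and $(0,1)$, and put
$$W=ik\psi(L)-\psi'(L),\qquad \xi=W^{-1}(ik\varphi(L)-\varphi'(L)).$$
For any solution $v$, $\operatorname{Im}(v'\bar v)$ is nonincreasing. For $v=\psi,\varphi$ it is thus nonpositive at $L$, which gives $|ikv-v'|\ge c_k(|v|+|v'|)$ there. For $v=\varphi-\xi\psi$ it is nonnegative at $L$, hence at $0$, which gives $\operatorname{Re}(k)|\xi|^2\le\operatorname{Im}\xi$. Consequently,

$$(3.7)\qquad C_k^{-1}\|T(L,0;z)\|\le|W|\le C_k\|T(L,0;z)\| .$$

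Take $k=1$. Then $W$ is entire in $z$, with no zeros in $\operatorname{Im}z\ge0$. So $\gamma_P$ is harmonic off $\mathbb R$. The even extension of $\log|W|$ from the upper half-plane has Laplacian $-2\,d\arg W(\lambda)$. For real $\lambda$, we have $\operatorname{Im}\xi>0$, so $-\arg W$ is, up to a constant and a uniformly bounded error, the Prüfer angle of $\varphi$ at $L$. That angle is $\pi D_L((-\infty,\lambda])+O(1)$. Taking expectations and dividing by $L$, we obtain $\Delta\gamma_P=2\pi N_P$.

Next, take $z=k^2$. Then $W=2ike^{-ikL}a(k)$, where $1/a$ is the transmission coefficient of $q\chi_L$. Thus,
$$\gamma_P(k^2)=\operatorname{Im}k+\lim_{L\to\infty}L^{-1}\mathbb E\log|a(k)|.$$
Let $-\kappa_j^2$ be the eigenvalues of $q\chi_L$ on the line. We use the standard facts that $|a|\ge1$ on $\mathbb R$, that
$$\prod_j\left|\frac{k-i\kappa_j}{k+i\kappa_j}\right|\le|a(k)|\le\exp\Big(|k|^{-1}\int_0^L|q|\Big)\qquad(\operatorname{Im}k>0),$$
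and the Zakharov–Faddeev trace formula [28], [5] in the form
$$\frac1\pi\int_0^\infty\log|a(\sqrt\lambda)|\sqrt\lambda\,d\lambda+\frac23\sum_j\kappa_j^3\le\frac18\int_0^Lq^2 .$$
There are at most $D_L((-\infty,0])+2$ of the $\kappa_j$. So the two-sided bound on $a$ gives $\gamma_P(iy)=\sqrt{y/2}+O(1)$. By the min-max principle, $\sum\kappa_j^3\ge\int_{-\infty}^0|\lambda|^{3/2}dD_L$. So the trace formula and Fatou's lemma give $S(\gamma_P)\le\mathbb E(q^2)$.

Finally, let $q$ be bounded and $\kappa$ large and positive. By (2.2) with $\Lambda=0$,
$$\gamma_P(-\kappa^2)=\kappa+\text{const}\cdot\kappa^{-1}-\tfrac18S(\gamma_P)\kappa^{-3}+o(\kappa^{-3}).$$
On the other hand, as in [11, §3], $w(x)=m(-\kappa^2,x)+\kappa$ is $O(\kappa^{-1})$ and satisfies
$$w'=q+2\kappa w-w^2,\qquad w(x)=-\int_x^\infty e^{-2\kappa(y-x)}(q-w^2)\,dy .$$
Thus, $2\kappa w\to-q$ in mean square, and $2\kappa\mathbb Ew=\mathbb Ew^2-\mathbb Eq$. Since $\gamma_P(-\kappa^2)=\kappa-\mathbb Ew$, comparing the $\kappa^{-3}$ terms gives $S(\gamma_P)=\mathbb E(q^2)$. □

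## 4. Adding one soliton

Fix $\Lambda$ and $p_*>0$. We identify $p\in(0,p_*]$ with $\lambda=\Lambda-p^2$, and write $G(p,p')=G_\Lambda(\lambda,\lambda')$. Let $X$ be a finite set of pairs $(p_j,c_j)\in(0,p_*]\times(0,\infty)$ with distinct $p_j$. The matrix
$$B_{ij}(x)=\frac{2\sqrt{c_ic_jp_ip_j}}{p_i+p_j}\,e^{-(p_i+p_j)x}$$
is positive definite, and

$$(4.1)\qquad \tau(x)=\det(1+B(x))=\sum_{V\subset X}\ \prod_{j\in V}c_je^{-2p_jx}\prod_{\substack{i,j\in V\\ i<j}}\Big(\frac{p_i-p_j}{p_i+p_j}\Big)^2 .$$

Let $\langle\,\cdot\,\rangle_x$ denote the average over $V$ with weights proportional to these terms. Put $q_X=\Lambda-2(\log\tau)''$. We need three classical facts about these reflectionless potentials; see [14], [6], [9], [10], and for the strip bound, [19].

(R1) The spectrum consists of the eigenvalues $\lambda_j=\Lambda-p_j^2$ and an absolutely continuous part $[\Lambda,\infty)$. The function $q_X$ is analytic in the strip $|\operatorname{Im}x|<1/p_*$, where $|q_X-\Lambda|\le2p_*^2(1-p_*|\operatorname{Im}x|)^{-2}$.

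(R2) The Jost solution at $z=\Lambda-\kappa^2$ is
$$u(x,\kappa)=e^{-\kappa x}\Big\langle\prod_{j\in V}\frac{\kappa-p_j}{\kappa+p_j}\Big\rangle_x.$$

(R3) Adding a new pair $(p,c)$ to $X$ multiplies $\tau$ by $1+cK(x,p)$, where

$$(4.2)\qquad K(x,p)=e^{-2px}\Big\langle\prod_{j\in V}\Big(\frac{p-p_j}{p+p_j}\Big)^2\Big\rangle_x=2p\int_x^\infty u(y,p)^2\,dy .$$

The new normalized eigenfunction $e$ satisfies

$$(4.3)\qquad \int_x^\infty e^2=\frac{cK(x,p)}{1+cK(x,p)} .$$

It follows that the normalized eigenfunctions $e_j$ of $q_X$ satisfy

$$(4.4)\qquad n_j(x):=\int_x^\infty e_j^2=c_j\frac{\partial\log\tau}{\partial c_j}=\langle1_{j\in V}\rangle_x=1-[(1+B(x))^{-1}]_{jj}.$$

LEMMA 4.1. (a) $-2px-2\sum_jn_j(x)G(p,p_j)\le\log K(x,p)\le-2px$.

(b) $0\le\log K(x,p)-\log K(x+\ell,p)\le2\ell\,r_\ell(\lambda)$, *with $r_\ell$ evaluated for $q_X(\cdot+x)$.*

(c) *For $\lambda>\Lambda$, $\|T(x,y;\lambda)\|$ is bounded in terms of $\lambda,\Lambda,p_*$ alone.*

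(d) *Let $f\in C_0^\infty((-\infty,\Lambda))$. Adding a pair to $X$ changes $D_\ell(f)$, evaluated for $q_X(\cdot+x)$, by at most $2C_f+4\|f\|_\infty$.*

*Proof.* (a) follows from (4.2), (4.4), and Jensen's inequality. (b) follows from the second formula in (4.2). For (c), note that $|u|\le1$ for imaginary $\kappa$, by (R2). Then $u'$ is bounded by (R1), and the Wronskian of $u$ and $\bar u$ has modulus $2|\kappa|$.

For (d), let $\tilde B$ be the enlarged matrix. By the Schur complement formula, the block of $(1+\tilde B)^{-1}$ belonging to the old indices is $(1+B)^{-1}+vv^t$ for some real vector $v$. Since $(1+\tilde B)^{-1}\le1$, we have $vv^t\le1$, that is, $\sum_jv_j^2\le1$. By (4.4), the old $n_j(x)$ change by a total of at most $1$. The new one lies in $[0,1]$. So
$$\sum_jf(\lambda_j)\,[n_j(x)-n_j(x+\ell)]$$
changes by at most $4\|f\|_\infty$. This sum is the trace in (3.3). □

## 5. A Poisson gas

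PROPOSITION 5.1. *Let $\gamma\in\mathcal G_0$, with $R,\Lambda$ as in (2.3), and put $p_*^2=\Lambda+R$. There is a stationary $P$ with $\gamma_P=\gamma$, concentrated on potentials obeying the bound in (R1), with the following property.*

*Let $f\in C_0^\infty((-\infty,\Lambda))$, let $\phi:\mathbb R\to[0,1]$ be Lipschitz, and put $\Phi_\ell=\phi(\ell^{-1}D_\ell(f))$. Then there is a measure $M$ on $(-\infty,\Lambda)$ with $0\le M\le N$ and*

$$(5.1)\qquad |M(g)-\ell^{-1}\mathbb E(\Phi_\ell D_\ell(g))|\le C_g/\ell,\qquad g\in C_0^\infty((-\infty,\Lambda)),$$

$$(5.2)\qquad \gamma M\le\big(\mathbb E(\Phi_\ell r_\ell)+C\gamma/\ell\big)N ,$$

*where $C$ depends only on $f$ and $\phi$.*

*Proof. Step 1: The intensity.* By (2.2), $\gamma(p)=p-\int G(p,p')\,dN(p')\ge0$. Dividing by $p$ and letting $p\downarrow0$, we get $2\int dN(p')/p'\le1$. So
$$\nu=\frac N{2\gamma}\le\frac N{2\delta p}$$
is a finite measure on $(0,p_*]$, without atoms. Define $\mathbf G\eta(p)=\int G(p,p')\eta(p')\,d\nu(p')$. The function $\mathbf G1$ is bounded: for $p'\ge p/2$ use $\int G\,dN\le p$, and for $p'<p/2$ use $G\le3p'/p$. Moreover,

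$$(5.3)\qquad \gamma+2\mathbf G\gamma=p .$$

The Green kernel is positive definite, so $\gamma$ is the only solution of (5.3) in $L^\infty(\nu)$.

*Step 2: The gas.* For $L>0$, put $c_0=e^{-2p_*L}$. Let $X$ be a Poisson process on $(0,p_*]\times(c_0,1)$ with intensity $d\nu(p)\,dc/c$. Let $x$ be independent of $X$ and uniform on $[-L,0]$. Let $P_L$ be the law of $q_X(\cdot+x)$, and write $\mathbb E_L$ for the expectation over $(X,x)$.

By (R1), along a subsequence, $P_L$ tends to a stationary $P$ obeying the bound in (R1). By Lemma 4.1(c), $\gamma_P=0$ on $(\Lambda,\infty)$. Until the end of this proof, $O(\cdot)$ may depend on $\gamma$ and $\ell$.

Mecke's formula [18, Theorem 4.1] says that for a Poisson process of intensity $\sigma$,
$$\mathbb E\sum_{y\in X}F(y,X)=\int\mathbb EF(y,X\cup\{y\})\,d\sigma(y).$$
We apply it using (4.3) and
$$\int_{c_0}^1\frac{cK}{1+cK}\,\frac{dc}c=h(K):=\log\frac{1+K}{1+c_0K}.$$
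This gives

$$(5.4)\qquad \frac1L\,\mathbb E_L\sum_jn_j(-L)\,\delta_{p_j}=2\eta_L\nu,\qquad \eta_L(p)=\frac1{2L}\mathbb E_Lh(K(-L,p)).$$

By Lemma 4.1(a), the $\eta_L$ are uniformly bounded. Passing to a further subsequence, we may suppose $\eta_L\to\eta$ weak-$*$ in $L^\infty(\nu)$.

For $0\le\Phi\le1$, put
$$M_L^\Phi=\ell^{-1}\mathbb E_L\Big(\Phi\sum_j[n_j(x)-n_j(x+\ell)]\,\delta_{p_j}\Big),\qquad t(p)=\frac{h(K(x,p))-h(K(x+\ell,p))}{2\ell}.$$
Since $0\le Kh'(K)\le1$, Lemma 4.1(b) gives $0\le t\le r_\ell=O(1)$. By Mecke's formula, $M_L^1=2(\mathbb E_Lt)\nu$. The average over $x$ telescopes, and $K\le1$ on $[0,\infty)$, so

$$(5.5)\qquad \mathbb E_Lt=\eta_L+O(1/L).$$

By Lemma 4.1(d), adding a pair changes $\Phi_\ell$ by at most $C/\ell$, where $C$ depends only on $f,\phi$. So Mecke's formula also gives

$$(5.6)\qquad M_L^{\Phi_\ell}\le2\,\mathbb E_L(\Phi_\ell r_\ell)\,\nu+(C/\ell)\,M_L^1 .$$

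*Step 3: Identifying $\eta$.* By (3.3), $|M_L^1(g)-\ell^{-1}\mathbb E_LD_\ell(g)|\le C_g/\ell$. Letting $L\to\infty$ and then $\ell\to\infty$, we find $N_P=2\eta\nu$ on $(-\infty,\Lambda)$. So by (2.2), $\gamma_P=p-2\mathbf G\eta$.

From (5.5) and $t\le r_\ell$, we get $\eta\le\mathbb Er_\ell$ for all $\ell$. By (3.6), $\eta\le\gamma_P$ almost everywhere with respect to $\nu$. That is,
$$\eta+2\mathbf G\eta\le p.$$

Conversely, $K(-L,p)\le1/c_0$, so $h(K)\ge\log K-\log2$ there. Lemma 4.1(a) and (5.4) then give $\eta_L+2\mathbf G\eta_L\ge p-O(1/L)$. Since $\mathbf G$ is symmetric and bounded on $L^\infty(\nu)$, this passes to the weak-$*$ limit.

Thus, $\eta$ solves (5.3), and so $\eta=\gamma$. It follows that $N_P=N$ below $\Lambda$, and $\gamma_P=\gamma$ by (2.2).

*Step 4: Conclusion.* The measures $M_L^{\Phi_\ell}\le M_L^1$ have uniformly bounded densities with respect to $\nu$. Let $M$ be a weak-$*$ limit point. Then $M\le2\gamma\nu=N$, and (5.1) follows from (3.3). Pass to the limit in (5.6) and multiply by $\gamma$ to get (5.2). □

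## 6. The ergodic components

Fix $\gamma\in\mathcal G$ and take $\gamma_n$ from Lemma 2.2. Put $J=\mathbb R$ if $\Lambda_n\to\infty$, and $J=(-\infty,\Lambda)$ if $\Lambda_n=\Lambda$. In either case, $\gamma=0$ on $\mathbb R\setminus J$.

Let $P_n$ be given by Proposition 5.1. By Theorem 3.1, $\mathbb E_n(q^2)=S(\gamma_n)$. So a subsequence converges to a stationary $P$ with $\mathbb E(q^2)\le S(\gamma)$. By (3.4), $N_P=\lim N_n=N$, and so $\gamma_P=\gamma$ by Lemma 2.1(c).

THEOREM 6.1. *Almost every ergodic component of $P$ has Lyapunov exponent $\gamma$ and density of states $N$.*

*Proof.* Fix $f\in C_0^\infty(J)$ and a strictly increasing Lipschitz $\phi:\mathbb R\to(0,1)$. Put $\Phi=\phi(N_q(f))$ and $a=\mathbb E\Phi$. Since $\Phi$ is translation invariant, $a^{-1}\Phi P$ is stationary. Define
$$\gamma^\Phi=\mathbb E(\Phi\gamma_q),\qquad N^\Phi=\mathbb E(\Phi N_q).$$
By Theorem 3.1, $a^{-1}\gamma^\Phi\in\mathcal G$ and $\Delta\gamma^\Phi=2\pi N^\Phi$. Also, $N^\Phi=\theta N$ with $0\le\theta\le1$.

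We first claim that

$$(6.1)\qquad \gamma^\Phi=\theta\gamma\qquad N\text{-almost everywhere.}$$

Off $J$ both sides vanish, since $0\le\gamma^\Phi\le\gamma$. On $J$, fix $\ell$ and let $n\to\infty$ in (5.1) and (5.2), along a subsequence. By Lemma 2.3, we get a measure $M_\ell\le N$ on $J$ for which (5.1) and (5.2) hold with the present $P,\gamma,N$. Here it is essential that the constants do not depend on $n$.

Now let $\ell\to\infty$. Then $\Phi_\ell\to\Phi$ almost surely. By (5.1), $M_\ell\to N^\Phi$ vaguely on $J$. Since $M_\ell\le N$, the densities converge weak-$*$ in $L^\infty(J,N)$. By (3.6), $\limsup_\ell\mathbb E(\Phi_\ell r_\ell(\lambda))\le\gamma^\Phi(\lambda)$ for every $\lambda$, with a locally uniform bound. So (5.2) yields $\theta\gamma\le\gamma^\Phi$, $N$-almost everywhere on $J$. The same argument for $1-\phi$ yields $(1-\theta)\gamma\le\gamma-\gamma^\Phi$. This proves (6.1).

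Put $v=\gamma^\Phi-a\gamma$. Then $\Delta v=2\pi(\theta-a)N$, and by (6.1),

$$(6.2)\qquad v\,\Delta v=2\pi(\theta-a)^2\gamma\,N\ge0 .$$

It follows that $v^2$ is subharmonic in the distributional sense. To see this, let $j_\varepsilon$ be a radial mollifier, $v_\varepsilon=v*j_\varepsilon$, and $0\le\zeta\in C_0^\infty(\mathbb C)$. Then
$$\int v_\varepsilon^2\,\Delta\zeta\ge2\int\zeta v_\varepsilon\,\Delta v_\varepsilon=4\pi\int[(\zeta v_\varepsilon)*j_\varepsilon]\,(\theta-a)\,dN .$$
Since $v$ is a difference of locally bounded subharmonic functions, $(\zeta v_\varepsilon)*j_\varepsilon\to\zeta v$ boundedly at every point. So (6.2) gives $\int v^2\Delta\zeta\ge0$.

By Lemma 2.1(c), applied to $\gamma$ and $a^{-1}\gamma^\Phi$, the means of $v^2$ over large disks tend to zero. Hence $v=0$ off $\mathbb R$, and so $N^\Phi=aN$.

Testing on $f$, we see that $N_q(f)$ and $\phi(N_q(f))$ are uncorrelated. As $\phi$ is strictly increasing, $N_q(f)$ is almost surely constant. Using countably many $f$, we conclude that $N_q=N$ on $J$ almost surely.

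If $J=\mathbb R$, Lemma 2.1(c) finishes the proof. If $J=(-\infty,\Lambda)$, then by Fubini's theorem, almost surely $\gamma_q=0$ almost everywhere on $[\Lambda,\infty)$. So (2.2) gives $\gamma_q=\gamma$. □

*Proof of Theorem* 1.1. Necessity, the identity $\gamma_P=\gamma$, and the bound $\mathbb E(q^2)\ge S(\gamma)$ follow from Theorem 3.1 and Lemma 2.1(c).

For sufficiency, take a typical ergodic component in Theorem 6.1. Almost all components have $\mathbb E(q^2)\ge S(\gamma)$, and the average is at most $S(\gamma)$, so almost all have equality.

For the last assertion, use $R_n=R$ and $\Lambda_n=\Lambda$. The bound in (R1) is then uniform in $n$. It is preserved under limits by Montel's theorem. □

## 7. Localization

We keep the notation of Section 6. Fix $s>0$ and $\ell\ge1$, and let $I\in\mathbb N\cup\{\infty\}$. Call a normalized eigenfunction $e$ of $H$ *$I$-good* if
$$\int_\ell^\infty e^2\le\frac12\le\int_0^\infty e^2$$
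and, for all integers $1\le i\le I$,

$$(7.1)\qquad \int_{(i+1)\ell}^\infty e^2\le e^{-2s\ell i},\qquad \int_{-\infty}^{-i\ell}e^2\le e^{-2s\ell i}.$$

Let $Z^I$ be the counting measure of the eigenvalues with $I$-good eigenfunctions.

LEMMA 7.1. *Let $P_k\to P$, with $\sup_{k,x}\mathbb E_k\int_x^{x+1}q^2<\infty$ and $H$ almost surely limit point under each of these laws. Let $I_k\to\infty$. Then for $0\le\zeta\in C_0^\infty(\mathbb R)$,*
$$\limsup_k\mathbb E_kZ^{I_k}(\zeta)\le\mathbb EZ^\infty(\zeta).$$

*Proof.* For large $k$, every $I_k$-good eigenfunction has at least half its mass in one fixed interval. By (3.3), the number of such eigenfunctions with eigenvalue in $\operatorname{supp}\zeta$ is bounded by a continuous function of $q$ that is bounded in $L^2(P_k)$.

By Skorokhod's representation and Fatou's lemma, it therefore suffices to treat a convergent sequence $q_k\to q$. Along a subsequence, the number of good eigenfunctions in question is constant, their eigenvalues converge, and the eigenfunctions converge locally uniformly. By (7.1), they converge in $L^2$. The limits are orthonormal $\infty$-good eigenfunctions for $q$. □

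PROPOSITION 7.2. *For the measure of Proposition 5.1 and any $\varepsilon>0$,*

$$(7.2)\qquad \mathbb EZ^\infty\ge\ell\,\big(1-6\varepsilon^{-1}\mathbb E(r_\ell-\gamma)_+\big)N\qquad\text{on }\{\gamma\ge s+\varepsilon\}.$$

*Proof.* Return to the gas $X$ of Section 5, with $I=\lfloor\sqrt L\rfloor$. Fix $p$ with $\gamma=\gamma(p)\ge s+\varepsilon$, and put
$$Y(x)=\frac{\log_+K(x,p)-\log_+K(x+\ell,p)}{2\ell},\qquad d_L=\mathbb E_L|Y(x)-\gamma| .$$
Then $0\le Y\le r_\ell=O(1)$. As in (5.5), $\mathbb E_LY=\eta_L+O(1/L)$, since $h-\log_+$ is bounded on $(0,1/c_0]$. Therefore,

$$(7.3)\qquad d_L\le2\,\mathbb E_L(r_\ell-\gamma)_++\gamma-\eta_L+O(1/L).$$

Let $\mathcal E$ be the event that
$$\frac1i\sum_{j=1}^i|Y(x\pm j\ell)-\gamma|\le\varepsilon\qquad\text{for }1\le i\le I\text{ and both signs.}$$
Apply the one-sided Hardy–Littlewood maximal inequality on each progression $x+\ell\mathbb Z$. It shows that $\mathcal E$ fails with probability at most $2d_L/\varepsilon+O(I/L)$.

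On $\mathcal E$, add a pair $(p,c)$ with $K(x+\ell,p)\le1/c\le K(x,p)$. By (4.3), the new eigenfunction, translated by $x$, has its median in $[0,\ell]$. Its two tails in (7.1) are at most
$$\frac{K(x+(i+1)\ell,p)}{K(x+\ell,p)}\qquad\text{and}\qquad\frac{K(x,p)}{K(x-i\ell,p)} .$$
Both ratios are at most $\exp(-2\ell\sum_{j=1}^iY(x\pm j\ell))\le e^{-2s\ell i}$, with the corresponding sign. So the eigenfunction is $I$-good.

The set of such $c\in(c_0,1)$ has $dc/c$-measure $2\ell Y(x)$. By Mecke's formula and $\gamma\ge\varepsilon$,
$$\mathbb E_LZ^I\ge2\ell\,\mathbb E_L(Y(x)1_{\mathcal E})\,\nu\ge\big[2\ell\gamma(1-3d_L/\varepsilon)-O(I/L)\big]\nu$$
on $\{\gamma\ge s+\varepsilon\}$. Now let $L\to\infty$, using (7.3), the weak-$*$ convergence $\eta_L\to\gamma$, and Lemma 7.1. □

*Proof of Theorem* 1.2. Let $\beta:\mathbb R\to[0,1]$ be Lipschitz, equal to $0$ below $s+\varepsilon$ and to $1$ above $s+2\varepsilon$. Apply (7.2) to $P_n$. Since $Z^\infty\ge0$, we may multiply the right side by $\beta(\gamma_n)$. Lemmas 2.3 and 7.1 then give, for the measure $P$ of Section 6,

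$$(7.4)\qquad \ell^{-1}\mathbb EZ^\infty\ge\beta(\gamma)\big(1-6\varepsilon^{-1}\mathbb E(r_\ell-\gamma)_+\big)N .$$

Let $\mathcal D_s$ be the family of normalized eigenfunctions with $\int_{|x|>r}e^2=O(e^{-2sr})$, and put
$$N^s=\mathbb E\sum_{e\in\mathcal D_s}\Big(\int_0^1e^2\Big)\delta_{\lambda(e)} .$$
By stationarity, the expected counting measure of those $e\in\mathcal D_s$ with median in $[0,\ell]$ is $\ell N^s$. So $N^s\ge\ell^{-1}\mathbb EZ^\infty$.

By Theorem 6.1 and (3.6), $\mathbb E(r_\ell-\gamma)_+\to0$ pointwise and locally boundedly. Letting $\ell\to\infty$ and then $\varepsilon\downarrow0$ in (7.4), we get $N^s\ge N$ on $\{\gamma>s\}$.

Now let $\Pi$ be the projection onto the orthogonal complement of $\mathcal D_s$ within the spectral subspace of $\{\gamma>s\}$. By (1.3), we have shown that $\mathbb E\operatorname{Tr}(\chi_1\Pi\chi_1)=0$. By stationarity, $\Pi=0$ almost surely. Taking all rational $s>0$ gives the assertions of the theorem for $P$, and hence for almost all of its ergodic components. □

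## 8. Examples

*Proof of Theorem* 1.3. If $N_P=\mu$ on $(-\infty,b)$, then $\gamma_P(z)-\int\log|z-\lambda'|\,d\mu(\lambda')$ is harmonic near $\operatorname{supp}\mu$. So $\gamma_P\ge0$ implies (1.6).

Conversely, assume (1.6). For large $\Lambda$, put
$$\gamma(z)=\operatorname{Re}\sqrt{\Lambda-z}-\int G_\Lambda(z,\lambda')\,d\mu(\lambda').$$
For $z$ in a fixed disk containing $\operatorname{supp}\mu$,
$$G_\Lambda(z,\lambda')\le\log(C\Lambda)+\log\frac1{|\operatorname{Re}z-\lambda'|}.$$
So $\gamma\ge\sqrt\Lambda-O(\log\Lambda)>0$ on that disk. By the minimum principle, $\gamma\ge0$ everywhere. Since $\gamma$ is continuous near $[\Lambda,\infty)$ and vanishes on it, it is subharmonic there too. Thus, $\gamma\in\mathcal G$ and $N=\mu$ below $\Lambda$. Now apply Theorems 1.1 and 1.2. □

*Proof of Theorem* 1.4. Multiplying by a cutoff, we may suppose that $I$ and $\operatorname{supp}F$ are compact subsets of an interval $(a,b)$. Put $v(z)=\int F(\lambda)\,\omega_a(z,d\lambda)$. This is bounded, nonnegative, and equal to $F$ on $[a,\infty)$. Its Laplacian is $2\partial_yv(\lambda+i0)\,d\lambda$ on $(a,\infty)$. This density is nonnegative where $F=0$, and bounded on $\operatorname{supp}F$.

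Let $\gamma_1\in\mathcal G$ be the Lyapunov exponent of a one-gap periodic potential with spectrum $[a,b]\cup[\Lambda,\infty)$. It vanishes on that set. On $(a,b)$, its density of states is
$$\frac{(c-\lambda)\,d\lambda}{2\pi\sqrt{(\lambda-a)(b-\lambda)(\Lambda-\lambda)}},\qquad\text{where}\quad\int_b^\Lambda\frac{(t-c)\,dt}{\sqrt{(t-a)(t-b)(\Lambda-t)}}=0 .$$
The equation for $c$ gives $c-b\ge C^{-1}\Lambda/\log\Lambda$. So the density on $(a,b)$ is at least $C^{-1}\sqrt\Lambda/\log\Lambda$.

For large $\Lambda$, therefore, $\gamma=\gamma_1+v$ is in $\mathcal G$, and $N$ has positive density on $(a,b)$. Moreover, $\gamma=F$ on $I$, $\gamma=0$ on $[\Lambda,\infty)$, and $\operatorname{supp}N\subset[a,\infty)$. Apply Theorems 1.1 and 1.2, recalling that $\operatorname{supp}N$ is the almost sure spectrum. □
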